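\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pE}{\tilde{\mathbf{E}}}
\newcommand{\SOS}{\mathrm{SOS}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\Exp}{\mathrm{Exp}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Id}{\mathbf{1}}
\numberwithin{equation}{section}

\begin{document}

\title[Sum-of-squares lower bounds for sparse matrices]{Sum-of-squares
lower bounds for sparse matrices from delocalized approximate eigenvectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no fixed level of the sum-of-squares hierarchy substantially
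improves on the eigenvalue bound $\frac12+\frac{\sqrt{d-1}}{d}$ for the
maximum cut of a random $d$-regular graph. For every fixed $d\ge4$ and every
fixed level, the value of the relaxation is at least
$\frac12+\frac{\sqrt{d-3}}{d}-o(1)$, and for infinitely many $d$ it
converges to the eigenvalue bound. The lower bound holds for all regular
graphs of large girth. We prove an analogous result as $d\to\infty$ for
random matrices with an arbitrary $d$-regular sparsity pattern. It follows
from a deterministic theorem: a well conditioned correlation matrix with
small off-diagonal entries extends to a pseudoexpectation of high degree.
\end{abstract}

\maketitle

\section{Introduction}

The largest eigenvalue of a symmetric matrix $X$ bounds the quadratic form
$\frac1N\langle x,Xx\rangle$ on the cube $\{\pm1\}^N$. This bound is nearly
attained precisely when $X$ has an approximate top eigenvector that is
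perfectly delocalized, in the sense that all its coordinates have the same
modulus. For the standard random matrix models, a union bound shows that
there is no such vector. It is a basic question in average-case complexity
whether an efficient algorithm can \emph{certify} this fact for a given
sample. The most powerful general method for producing such certificates is
the sum-of-squares hierarchy.

For the Gaussian orthogonal ensemble (GOE), the hierarchy is known to fail.
This was shown at degree $2$ in \cite{MS}, at degree $4$ in \cite{KB,MRX},
at degree $6$ in \cite{Ku}, and up to degree $N^\delta$ in \cite{GJJPR}.
These proofs use that the top eigenvectors span a uniformly random subspace.
Nothing of the kind is true for sparse matrices, where much less is known.

Our starting point is an idea of Shou and van Handel \cite{SvH}. Although the
individual eigenvectors of a sparse random matrix are inaccessible, the
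projection onto many eigenvectors near the edge has a flat diagonal for every
sparsity pattern. A Gaussian superposition of these eigenvectors is therefore
delocalized. In this paper we keep the covariance of such a superposition,
and replace its vanishing higher cumulants by ones that enforce $x_i^2=1$.
We will show that sums of squares of fixed degree cannot distinguish the
result from a probability distribution.

\subsection{Sum-of-squares relaxations}

\begin{defn}[Pseudoexpectation]
A \emph{pseudoexpectation of degree $2D$} is a linear functional $\pE$ on the
real functions on $\{\pm1\}^N$ such that $\pE1=1$ and $\pE f^2\ge0$ for every
polynomial $f$ of degree at most $D$. We write
$$
	\SOS_{2D}(X):=\max\tfrac1N\pE\langle x,Xx\rangle,
$$
where the maximum is over all such functionals.
\end{defn}

If $G$ is a $d$-regular graph with adjacency matrix $A$, the largest fraction
$\MC(G)$ of its edges that lie in a cut is at most
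$$
	\MC_{2D}(G):=\frac12+\frac{\SOS_{2D}(-A)}{2d}.
$$
This bound is nonincreasing in $D$, and is the value of a semidefinite
program of size $N^{O(D)}$. We recall what is known for random graphs.

\begin{thm}[Low degrees]\label{thm:known}
Fix $d\ge3$, and let $G$ be a uniformly random $d$-regular graph on
$N\to\infty$ vertices. With probability $1-o(1)$:
\begin{enumerate}[a.]
\item $\MC(G)=\frac12+\frac{P_*+o_d(1)}{\sqrt d}$, where
$P_*\approx0.763$ is the Parisi constant.
\item $\MC_2(G)=\frac12+\frac{\sqrt{d-1}}{d}+o(1)$.
\item $\MC_4(G)\ge\frac12+(1-o_d(1))\frac{\sqrt{d-1}}{d}$.
\end{enumerate}
Here $o_d(1)$ denotes a quantity that vanishes as $d\to\infty$.
\end{thm}

\begin{proof}
See \cite{DMS} for part a., \cite{Fr,MS} for part b., and \cite{MRX} for
part c.
\end{proof}

The problem is whether the gap between parts a.\ and b.\ survives at higher
degrees. It is conjectured in \cite{GJJPR} that it does, even up to degree
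$N^\delta$. Planted models and the weaker local statistics hierarchy provide
evidence for this \cite{BBKMW,KY}. To our knowledge, however, part c.\ has
not been extended even to degree $6$. For the related independent set problem
on sparse random graphs, lower bounds at every fixed degree were proved in
\cite{KPX}; these require $d$ to be large in terms of $D$, and do not identify
the leading constant.

\subsection{Main results}

Our first result settles this problem at every fixed degree.

\begin{thm}[Maximum cut]\label{thm:cut}
Fix $d\ge4$, $D\ge1$ and $\varepsilon>0$. Let $\theta_d:=\sqrt{d-1}$ if $d-1$
is the square of an odd integer, and $\theta_d:=\sqrt{d-3}$ otherwise. Then
$$
	\MC_{2D}(G)\ge\frac12+\frac{\theta_d}{d}-\varepsilon
$$
holds in each of the following situations:
\begin{enumerate}[(i)]
\item for every $d$-regular graph $G$ of girth at least
$g_0(d,D,\varepsilon)$;
\item with probability $1-o(1)$, for a uniformly random $d$-regular graph
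$G$ on $N\to\infty$ vertices.
\end{enumerate}
\end{thm}

Here $D$ may be arbitrarily large compared with $d$. For example, the
relaxation of any fixed degree has value $\frac45+o(1)$ on a random
$10$-regular graph, which is exactly the eigenvalue bound. Part (i) makes no
assumption on the spectrum of $G$.

Our second result concerns the model of \cite{SvH}, in which the underlying
graph need not resemble a tree.

\begin{thm}[Arbitrary sparsity patterns]\label{thm:pattern}
Let $G$ be a simple $d$-regular graph on $[N]$, and let
$X_{ij}=1_{i\sim j}g_{ij}$, where the $g_{ij}=g_{ji}$ are i.i.d.\ standard
Gaussians or i.i.d.\ uniform signs. For every fixed $D$,
$$
	\E\,\SOS_{2D}(X)\ge(2-o_d(1))\sqrt d
$$
uniformly in $N$ and $G$.
\end{thm}

For comparison, the expected maximum of $\frac1N\langle x,Xx\rangle$ over the
cube is at most $2\sqrt{d\log2}<1.67\sqrt d$ by the subgaussian maximal
inequality, while $\E\|X\|=(2+o(1))\sqrt d$ when $d\gg\log N$ \cite{BvH}. In
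the latter regime, no fixed degree improves on the eigenvalue bound to
leading order, whatever the sparsity pattern.

\begin{ex}
Let $G$ be a disjoint union of complete graphs on $d+1$ vertices. When $D>d$,
a pseudoexpectation of degree $2D$ restricts to a true expectation on each
block, so the relaxation is exact. Thus $d$ must be large in terms of $D$ in
Theorem \ref{thm:pattern}, in contrast to Theorem \ref{thm:cut}.
\end{ex}

Theorem \ref{thm:pattern} is a consequence of a deterministic statement that
is independent of the dimension.

\begin{thm}[Extension]\label{thm:ext}
For all $K,D\ge1$ there exists $\eta_0(K,D)>0$ with the following property.
Let $M$ be a symmetric matrix of any size such that
$$
	M_{ii}=1,\qquad K^{-1}\Id\le M\le K\Id,\qquad
	\max_{i\ne j}|M_{ij}|\le\eta_0(K,D).
$$
Then there is a pseudoexpectation of degree $2D$ with
$\pE x_ix_j=M_{ij}$ for all $i,j$.
\end{thm}

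At degree $4$, a theorem of this kind is due to Mohanty, Raghavendra and Xu
\cite{MRX}. The closest work at higher degrees is that of Kunisky \cite{Ku},
who defines pseudomoments by sums over forests. His general theorem applies to
projections of nearly full rank. He conjectured that a further correction is
needed for projections of low rank, which are the ones that arise at the
spectral edge. The term $\Omega$ in section \ref{sec:ext} provides such a
correction.

All our results concern fixed $D$. We do not prove the conjecture of
\cite{GJJPR} at degree $N^\delta$, and for the GOE the theorem of that paper
is stronger than ours.

\subsection{Outline}

In both constructions, the cumulants are the derivatives of the Legendre
transform of an approximate free energy. Section \ref{sec:cum} develops the
calculus that controls them. Section \ref{sec:ext} proves Theorem
\ref{thm:ext} using the adaptive TAP free energy of Opper and Winther
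\cite{OW}. Section \ref{sec:pattern} applies it to a smoothed spectral
projection, following the strategy of \cite{SvH}.

Section \ref{sec:cut} proves Theorem \ref{thm:cut} using the Bethe free
energy, whose use for approximating correlations is known as linear response
\cite{WT}. The underlying random field is a softened form of the equitable
planted model of \cite{BBKMW}. Positivity is reduced to the case of a single
cluster of vertices by a localization argument borrowed from the theory of
many-body Schr\"odinger operators \cite[Chapter 3]{CFKS}.

\section{Cumulants and tensor norms}\label{sec:cum}

\subsection{Tensors}

A tensor of order $k$ is an array with $k$ indices, each ranging over a finite
or countable set. Dividing the indices into two nonempty groups, left and
right, turns it into a matrix called a \emph{flattening}. For $k\ge2$, let
$\|F\|_\flat$ be the largest operator norm of a flattening of $F$. We write
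$\|F\|_2$ for the Euclidean norm of the entries.

We use three elementary facts without comment. Fixing one or more indices of
$F$ leaves an array of Euclidean norm at most $\|F\|_\flat$. The \emph{copy
tensor} $1_{i_1=\cdots=i_k}$ has $\flat$-norm one. Multiplying the entries by
$1_{i_a=i_b}$ does not increase the $\flat$-norm, as on each flattening this
either deletes rows or columns or extracts a block diagonal part.

The following estimate is standard, cf.\ the merging estimates of \cite{DNY}.

\begin{lem}[Contraction]\label{lem:contract}
Let $F\cdot F'$ be obtained by contracting one or more indices of $F$ with
indices of $F'$, so that each tensor retains a free index. Then
$\|F\cdot F'\|_\flat\le\|F\|_\flat\|F'\|_\flat$.
\end{lem}

\begin{proof}
Fix a flattening of $F\cdot F'$. After exchanging $F,F'$ if necessary, $F$ has
a left index and $F'$ has a right index. Place the contracted indices on the
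right in $F$ and on the left in $F'$. The given flattening is the product of
these two flattenings, each tensored with an identity.
\end{proof}

\subsection{Functionals with prescribed cumulants}

Write $x^S=\prod_{i\in S}x_i$ and $\partial^S=\prod_{i\in S}\partial_i$. Given
numbers $\kappa_S$ for $2\le|S|\le2D$, set $\kappa_S=0$ for all other sets,
and define a linear functional on the functions on the cube by
\begin{equation}\label{eq:def}
	\pE x^S:=\sum_{\text{partitions }\pi\text{ of }S}\ \prod_{S'\in\pi}
	\kappa_{S'}.
\end{equation}
Let $\tilde W(h):=\log\pE e^{\langle h,x\rangle}$ for $h$ near $0$. Its
derivatives at $0$ are the \emph{cumulant tensors} $\tilde\kappa$ of $\pE$.
On distinct indices they equal the prescribed $\kappa_S$. The remaining
entries are determined by the identity
$\partial_i^2\tilde W+(\partial_i\tilde W)^2=1$, which gives
\begin{equation}\label{eq:bool}
	\tilde\kappa_{ii}=1,\qquad
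	\tilde\kappa_{ii\alpha}+\sum_{\alpha=\alpha'\sqcup\alpha''}
	\tilde\kappa_{i\alpha'}\tilde\kappa_{i\alpha''}=0.
\end{equation}
Here $\alpha$ is a nonempty list of indices, and the sum is over its ordered
splittings into two nonempty sublists. Approximate solutions of
\eqref{eq:bool} are close to exact ones.

\begin{lem}[Stability]\label{lem:stab}
Let $\kappa,\tilde\kappa$ be families of symmetric tensors of orders
$2,\ldots,2D$, and let $\delta\le1$. Assume that $\tilde\kappa$ satisfies
\eqref{eq:bool}, that $\kappa_{ii}=1$ and $\|\kappa\|_\flat\le L$, and that
$\kappa$ satisfies the second equation in \eqref{eq:bool} up to an error of
$\flat$-norm at most $\delta$ in $(i,\alpha)$. Assume also that the part of
$\tilde\kappa-\kappa$ with distinct indices has $\flat$-norm at most $\delta$.
Then $\|\tilde\kappa-\kappa\|_\flat\le C_{D,L}\delta$.
\end{lem}

\begin{proof}
We use induction on the order, the case of order two being trivial. Each
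product in \eqref{eq:bool} is the contraction of a copy tensor with two
tensors of lower order. By Lemma \ref{lem:contract} and the induction
hypothesis, $1_{i_a=i_b}(\tilde\kappa-\kappa)$ therefore has norm $O(\delta)$
for all $a\ne b$. Expanding $1-\prod_{a<b}(1-1_{i_a=i_b})$ gives the same
bound for the part of $\tilde\kappa-\kappa$ whose indices are not distinct.
\end{proof}

To test positivity, we use the Appell polynomials
$$
	\psi_S(x):=\partial_y^S\,e^{\langle y,x\rangle-\tilde W(y)}\big|_{y=0}.
$$
These are multilinear with leading term $x^S$, so those with $|S|\le D$ form a
basis of the polynomials of degree at most $D$ on the cube. For a matrix $U$
indexed by nonempty sets of size at most $D$, define for $|S|,|T|\le D$
\begin{equation}\label{eq:Exp}
	\Exp(U)_{S,T}:=\sum\prod_jU_{S_j,T_j}.
\end{equation}
The sum is over unordered families of pairs $(S_j,T_j)$ such that the $S_j$
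partition $S$ and the $T_j$ partition $T$. Differentiating
$e^{\tilde W(y+z)-\tilde W(y)-\tilde W(z)}$ yields
\begin{equation}\label{eq:gram}
	\pE\psi_S\psi_T=\Exp(\tilde\kappa)_{S,T},
\end{equation}
where $\tilde\kappa$ is viewed as the matrix
$\tilde\kappa_{S,T}=\partial^S\partial^T\tilde W(0)$.

Divide our matrices into blocks according to $(|S|,|T|)$, and list each set in
increasing order. The term of \eqref{eq:Exp} with a given pattern of positions
is then a submatrix of a tensor product of blocks of $U$. In particular, if
$\|U\|,\|U'\|\le L$,
\begin{equation}\label{eq:lip}
	\|\Exp(U)\|\le C_{D,L},\qquad
	\|\Exp(U)-\Exp(U')\|\le C_{D,L}\|U-U'\|.
\end{equation}

\subsection{Legendre transforms}

Let $\Gamma$ be analytic near a critical point $m^*$ at which its Hessian
$H(m):=\nabla^2\Gamma(m)$ is invertible. Its Legendre transform $W$ is defined
near $0$ by $W(0)=0$ and $\nabla W(\nabla\Gamma(m))=m$. For $k\ge2$, we have
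the classical tree expansion
\begin{equation}\label{eq:tree}
	(\nabla^kW)(\nabla\Gamma(m))=\sum_\tau\mathrm{val}_\tau(m).
\end{equation}
Here $\tau$ ranges over trees with $k$ labelled leaves whose internal vertices
have degree at least three. The tensor $\mathrm{val}_\tau$ is obtained by
placing $H(m)^{-1}$ on every edge and $-\nabla^p\Gamma(m)$ at every internal
vertex of degree $p$, and contracting. The formula follows by induction from
$\nabla^2W=H^{-1}$, using $\nabla_h=H^{-1}\nabla_m$ and
$\partial H^{-1}=-H^{-1}(\partial H)H^{-1}$. By Lemma \ref{lem:contract}, the
$\flat$-norm of a contraction along a tree is at most the product of the norms
of its factors.

\section{Proof of the extension theorem}\label{sec:ext}

Let $M$ have unit diagonal, spectrum in $[K^{-1},K]$, and off-diagonal entries
of modulus at most $\eta$. In this section, implicit constants depend only on
$K,D$ and on the number of derivatives taken. We write $[v]$ for the diagonal
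matrix of a vector $v$ and $\circ$ for the entrywise product. Scalar functions
act on vectors entrywise.

Call a tensor-valued analytic function $F$ near $0\in\R^N$ \emph{tame} if
$\|\nabla^kF(0)\|_\flat=O(1)$ for every $k\ge0$. When $F$ is vector-valued,
the condition for $k=0$ is replaced by $\|F(0)\|_\infty=O(1)$. By Lemma
\ref{lem:contract} and the product and chain rules, tameness is preserved by
differentiation, matrix products, the operations $[\,\cdot\,]$ and $\diag$,
and composition with tame maps that fix the origin. By induction on the order
of the derivative, the inverse of a tame matrix $F$ is tame if
$\|F(0)^{-1}\|=O(1)$, and the inverse of a tame map $F$ fixing the origin is
tame if $\|\nabla F(0)^{-1}\|=O(1)$.

\subsection{The free energy}

Consider the tame functions
$$
	\chi:=(M^{-1}+[\lambda])^{-1},\qquad u:=1-\diag\chi
$$
of $\lambda\in\R^N$. The Jacobian of $\lambda\mapsto u$ is $\chi\circ\chi$,
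and $M\circ M\ge K^{-1}\Id$ by the Schur product theorem. This map thus has a
tame inverse $\lambda=\Lambda(u)$ with symmetric Jacobian. We may therefore
define $\Omega$ by $\Omega(0)=0$ and
$\nabla\Omega(u)=\Lambda(u)-\frac{u}{1-u}$.

Let $\hat\chi$ be the off-diagonal part of $\chi$. Since
$([1-u]^2+\hat\chi\circ\hat\chi)\nabla\Lambda=\Id$, we have
\begin{equation}\label{eq:B}
	B:=\nabla^2\Omega=\nabla\Lambda-[1-u]^{-2}
	=-[1-u]^{-2}(\hat\chi\circ\hat\chi)\nabla\Lambda.
\end{equation}
We now substitute $u=m^2$ and define
$$
	\Gamma(m):=\frac12\langle m,(M^{-1}-\Id)m\rangle
	+\sum_i\int_0^{m_i}\operatorname{artanh}t\,dt+\frac12\Omega(m^2).
$$
This function is even, its gradient is tame, and its Hessian is
\begin{equation}\label{eq:H}
	H(m)=\chi^{-1}+2[m]B[m].
\end{equation}
Let $W$ be its Legendre transform at $m^*=0$, and let $\kappa$ be the family of
derivatives of $W$ at $0$. Then $\nabla W$ is tame and $\kappa_{ij}=M_{ij}$.
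Our candidate $\pE$ is defined by \eqref{eq:def}.

\begin{lem}[Small entries]\label{lem:small}
For all $a,c$ and $k\ge0$ we have
$\|\nabla^k\hat\chi_{ac}(0)\|_2=O(\eta)$, in any of the variables
$\lambda,u,m$. For $p\ge2$, every entry of $\nabla^p\Omega(0)$ is $O(\eta)$.
\end{lem}

\begin{proof}
The expansion $\chi=\sum_k(-1)^kM([\lambda]M)^k$ gives
$$
	\|\nabla_\lambda^k\chi_{ac}(0)\|_2^2\le
	k!^2\big((M\circ M)^{k+1}\big)_{ac}.
$$
The matrix $M\circ M-\Id$ has entries in $[0,\eta^2]$ and row sums at most
$K^2$, so the right-hand side is $O(\eta^2)$ for $a\ne c$. By the chain rule,
the bound survives tame substitutions.

By \eqref{eq:B}, each entry of $\nabla^p\Omega(0)$ is a bounded linear
combination of sums
$\sum_c(\partial\hat\chi_{ac})(\partial'\hat\chi_{ac})
(\partial''(\nabla\Lambda)_{cb})$, where $\partial,\partial',\partial''$ are
partial derivatives at $0$. The first factor is $O(\eta)$, and the other two
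have bounded Euclidean norm in $c$.
\end{proof}

\subsection{The Boolean constraint}

Small entries need not imply a small operator norm. They do so when three
tensors share a pair of indices.

\begin{lem}\label{lem:three}
Let $P_{ac\alpha},Q_{ac\beta},Z_{ac\gamma}$ have $\flat$-norm at most one,
where $\alpha,\beta,\gamma$ are lists of indices that are not all empty.
Suppose that $\|P_{ac\,\cdot}\|_2,\|Q_{ac\,\cdot}\|_2\le\eta$ for all $a,c$.
Then $F_{a\alpha\beta\gamma}:=\sum_cP_{ac\alpha}Q_{ac\beta}Z_{ac\gamma}$
satisfies $\|F\|_\flat\le\eta$.
\end{lem}

\begin{proof}
Fix a flattening of $F$, and assume without loss of generality that $a$ is on
the left. One of the three factors has an index on the right. Flatten that
factor with $a,c$ on the left, which gives an operator of norm at most one. Up
to tensoring with identities, the flattening of $F$ is this operator followed
by one that is block diagonal in $a$. The entries of the $a$th block are the
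products of the other two factors. One of those is $P$ or $Q$, so the block
has Euclidean norm at most $\eta$.
\end{proof}

\begin{lem}[Approximate cumulants]\label{lem:defect}
We have $\|\tilde\kappa-\kappa\|_\flat=O(\eta)$ up to order $2D$.
\end{lem}

\begin{proof}
Let $e_i:=\partial_i^2W+(\partial_iW)^2-1$, evaluated at $h=\nabla\Gamma(m)$.
As $\chi_{ii}=1-m_i^2$, we have $e_i=(H^{-1}-\chi)_{ii}$. By \eqref{eq:H} and
\eqref{eq:B},
$$
	e_i=-2\big(\chi[m]B[m]H^{-1}\big)_{ii}
	=2\sum_am_a\sum_c\hat\chi_{ac}^2Z_{aci},
$$
where
$$
	Z_{aci}:=\big(\chi[1-m^2]^{-2}\big)_{ia}
	\big(\nabla\Lambda\,[m]H^{-1}\big)_{ci}.
$$
The tensor $Z$ is tame, being a contraction of a copy tensor with two tame
matrices. When we differentiate $e_i$ at $m=0$, exactly one derivative must
fall on the factor $m_a$, which makes $a$ a free index. Lemmas
\ref{lem:small} and \ref{lem:three} then show that each derivative of $e$ has
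$\flat$-norm $O(\eta)$. The same is true in the variable $h$, since
$m=\nabla W(h)$ is tame. These derivatives are the errors of $\kappa$ in
\eqref{eq:bool}, so Lemma \ref{lem:stab} applies.
\end{proof}

\subsection{Positivity}

We will show that the matrix \eqref{eq:gram} is nonsingular, and obtain its
positivity by continuity. The point is that it becomes nearly triangular when
one of its arguments is expressed in the variable $m$. For nonempty $S,T$, let
$$
	U_{S,T}:=\partial_m^T\big[(\partial^S\tilde W)(\nabla\Gamma(m))\big]
	\big|_{m=0},
$$
and denote by $U^{k,l}$ the block with $|S|=k$ and $|T|=l$, where $k,l\le D$.

\begin{lem}[Triangularity]\label{lem:tri}
We have $\|U\|=O(1)$ and $U^{1,1}=\Id$. If $l\ge k$ and $(k,l)\ne(1,1)$, then
$\|U^{k,l}\|=O(\eta)$.
\end{lem}

\begin{proof}
Clearly $U^{1,1}=MM^{-1}$. By Lemma \ref{lem:defect} and the chain rule,
replacing $\tilde W$ by $W$ changes $U$ by $O(\eta)$, and we make this
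replacement. The first claim then follows from tameness, and the case $k=1$
of the last claim from $\nabla W(\nabla\Gamma(m))=m$.

Let $l\ge k\ge2$, and differentiate \eqref{eq:tree} $l$ times at $0$. We
obtain a sum over trees with $k$ leaves whose edges carry $M$. An internal
vertex $v$ now has degree $p_v\ge2$, receives $q_v$ of the $l$ derivatives,
and carries $-\nabla^{p_v+q_v}\Gamma(0)$. As $\Gamma$ is even, we may assume
that all $p_v+q_v$ are even. Since
$$
	\sum_v(p_v-2)=k-2<l=\sum_vq_v,
$$
some vertex has $q_v>p_v-2$, and hence $q_v\ge p_v\ge2$.

The $q_v$ derivative indices at this vertex are distinct elements of $T$. Thus
only the term $\frac12\Omega(m^2)$ of $\Gamma$ contributes to it. That term is
even in each coordinate. Consequently $q_v=p_v=:p$, the indices on the edges
at $v$ are a permutation of the derivative indices $a_1,\ldots,a_p$, and the
vertex contributes the factor
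$$
	-2^{p-1}\partial_{a_1}\cdots\partial_{a_p}\Omega(0)=O(\eta).
$$
Each of the $p$ branches at $v$ contains a leaf. Flatten each branch with its
leaves on the left and all its other free indices on the right. For each
permutation, our term is a submatrix of the tensor product of these
flattenings, multiplied on the right by a diagonal matrix with entries
$O(\eta)$. Its norm is therefore $O(\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ext}]
Consider \eqref{eq:Exp} for $|T|\ge|S|$. The terms in which all sets are
singletons sum to the identity. Every other term has a factor from a block
$U^{k,l}$ with $l\ge k$ and $(k,l)\ne(1,1)$. Thus $\Exp(U)$ is within
$O(\eta)$ of a block triangular matrix with identity diagonal blocks and norm
$O(1)$. As there are only $D+1$ block rows, $\Exp(U)$ is invertible when
$\eta\le\eta_0(K,D)$.

Suppose that $f=\sum_{|S|\le D}f_S\psi_S$ satisfies $\pE fg=0$ for all $g$ of
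degree at most $D$. Then all derivatives of order at most $D$ of
$$
	h\mapsto e^{-\tilde W(h)}\,\pE\big[fe^{\langle h,x\rangle}\big]
	=\sum_Sf_S\,\partial_y^S
	e^{\tilde W(y+h)-\tilde W(y)-\tilde W(h)}\big|_{y=0}
$$
vanish at $0$. Substituting $h=\nabla\Gamma(m)$ and applying $\partial_m^T$
gives $\sum_Sf_S\Exp(U)_{S,T}=0$ for all $|T|\le D$, so $f=0$. Hence the
matrix $(\pE x^Sx^T)_{|S|,|T|\le D}$ is nonsingular.

This argument applies to $M_t=(1-t)\Id+tM$ for every $t\in[0,1]$, and the
moments depend continuously on $t$. For $t=0$ we have $\Omega=0$ and
$W(h)=\sum_i\log\cosh h_i$, so the moment matrix is the identity. It is
therefore positive definite for $t=1$.
\end{proof}

\section{Proof of the lower bound for arbitrary sparsity patterns}
\label{sec:pattern}

Let $Y:=X/\sqrt d$, and let $\rho_{\rm sc}$ be the semicircle law on $[-2,2]$.
It is shown in \cite{SvH} that spectral projections of $Y$ near the edge have a
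flat diagonal when $d\gg\log N$. We must also control the off-diagonal entries,
but only in most rows. For this purpose the moment method suffices, and no
relation between $d$ and $N$ is needed.

\begin{lem}[Flat projections]\label{lem:flat}
For every continuous $\phi$ of polynomial growth,
$$
	\E\Big\|\phi(Y)e_i-\Big(\int\phi\,d\rho_{\rm sc}\Big)e_i\Big\|_\infty
	\to0\quad\text{as }d\to\infty,
$$
uniformly in $N$, $G$ and the coordinate vector $e_i$.
\end{lem}

\begin{proof}
First let $\phi(t)=t^k$. We have $\E(Y^k)_{ij}=0$ for $j\ne i$ by symmetry of
the entries. Wigner's count of closed walks gives
$\E(Y^k)_{ii}=\int t^kd\rho_{\rm sc}+O(\frac1d)$, as each step to a new
vertex can be made in $d-O(1)$ ways.

Next, $\mathrm{Var}\,(Y^k)_{ij}$ is a sum of terms of size $O(d^{-k})$ over
pairs of walks from $i$ to $j$ that share an edge and together use each of
their edges at least twice. Their union is connected and has at most $k$
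edges. We claim that it has at most $k-1$ vertices other than $i,j$. This is
clear if $i\ne j$. If $i=j$ and the claim failed, the union would be a tree
with each edge used exactly twice, and the two closed walks could not share an
edge. Hence the variance is $O(\frac1d)$. For
$\xi_j:=(Y^k)_{ij}-\E(Y^k)_{ij}$, hypercontractivity now gives
$$
	\E\max_j\xi_j^4\le9^k\sum_j(\E\xi_j^2)^2
	\le O(\tfrac1d)\,\E(Y^{2k})_{ii}=O(\tfrac1d).
$$
This proves the lemma for polynomials. For general $\phi$ and a polynomial
$p$, convergence of the moments implies
$\E\|(\phi-p)(Y)e_i\|_2^2\to\int(\phi-p)^2d\rho_{\rm sc}$, which can be made
arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pattern}]
Fix $0<\varepsilon<1$ and a continuous $\phi_0\ge0$ supported in
$[2-\varepsilon,2]$ with $\int\phi_0\,d\rho_{\rm sc}=1$. Let
$\phi:=\varepsilon+(1-\varepsilon)\phi_0$ and $P:=\phi(Y)$. Choose
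$$
	K:=\max\{2/\varepsilon,\|\phi\|_\infty+1\},\qquad
	\eta:=\min\{\eta_0(K,D),\varepsilon/2\}.
$$
Call $i$ \emph{good} if $\|Pe_i-e_i\|_\infty\le\eta$. By Lemma
\ref{lem:flat}, each $i$ is good with probability $1-o_d(1)$. Let $M_{ii}=1$,
let $M_{ij}=P_{ij}$ for distinct good $i,j$, and let all other entries of $M$
vanish. Then $M$ satisfies the assumptions of Theorem \ref{thm:ext}. As $Y$
has zero diagonal,
$$
	N\,\SOS_{2D}(Y)\ge\mathrm{Tr}(YM)\ge\mathrm{Tr}(YP)
	-2\|\phi\|_\infty\sum_{i\text{ not good}}\|Ye_i\|_2.
$$
The last sum has expectation $o_d(1)N$ by Cauchy--Schwarz, since
$\E\|Ye_i\|_2^2=1$. Finally, Lemma \ref{lem:flat} yields
$\frac1N\E\,\mathrm{Tr}(YP)\to\int t\phi(t)\,d\rho_{\rm sc}
\ge(1-\varepsilon)(2-\varepsilon)$.
\end{proof}

\section{Proof of the lower bound for fixed \texorpdfstring{$d$}{d}}
\label{sec:cut}

When $d$ is fixed, neighboring coordinates of an approximate eigenvector have
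a fixed nonzero correlation, and Theorem \ref{thm:ext} does not apply for
large $D$. We will instead model the correlations at short distances by a true
random field on the infinite $d$-regular tree $\T$.

\begin{prop}\label{prop:tree}
Let $(y_1,\ldots,y_d)$ be exchangeable with full support on $\{\pm1\}^d$.
Define $\mu:=\E y_1$, $\sigma^2:=1-\mu^2$ and
$\gamma:=\mathrm{Var}(\sum_jy_j)/(d\sigma^2)$, and suppose that
\begin{equation}\label{eq:cond}
	\mu^2(d-\gamma)^2<4(d-1)(1-\gamma).
\end{equation}
For all $D$ and $\varepsilon>0$, every $d$-regular graph of sufficiently large
girth has a pseudoexpectation of degree $2D$ such that
$|\pE x_ux_v-\mu|\le\varepsilon$ for every edge $uv$.
\end{prop}

In the proof, implicit constants depend only on $d,D$ and the law of $y$. Note
that $0<\gamma<1$, and that $y_1,y_2$ have correlation coefficient
$\beta:=-\frac{1-\gamma}{d-1}$.

\subsection{The free energy}

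The \emph{star} of a vertex $v$ consists of $v$ and its neighbors. Define a law
on its spins by letting $x_v$ be uniform, and letting $(x_ux_v)_{u\sim v}$ be an
independent copy of $y$. The laws of adjacent stars agree on their common edge.
Gluing them gives an automorphism invariant random field on $\T$ with the
following Markov property: given the two spins of an edge, the two sides of
that edge are independent.

On $\T$, or on any $d$-regular graph of girth at least five, let $\mathcal I$ be
the family of nonempty subsets of stars. Let $m_I^*$ be the mean of $x^I$ under
the law of a star that contains $I$. For $m\in\R^{\mathcal I}$ and a star or an
edge $E$, put
$$
	b_E(x):=2^{-|E|}\Big(1+\sum_{\varnothing\ne I\subseteq E}m_Ix^I\Big),
	\qquad x\in\{\pm1\}^E.
$$
Writing $b_v$ for the function attached to the star of $v$, we define the Bethe
free energy
\begin{equation}\label{eq:bethe}
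	\Gamma(m):=\sum_v\sum_xb_v(x)\log b_v(x)-\sum_e\sum_xb_e(x)\log b_e(x).
\end{equation}
Only its derivatives of order $k\ge2$ at $m^*$ will be used. They are well
defined also on $\T$, have bounded entries, and vanish unless all indices lie
in one star. Their $\flat$-norms are $O(1)$ by the Schur test. Let
$H:=\nabla^2\Gamma(m^*)$.

\begin{lem}[Hessian]\label{lem:hess}
There are constants $c_0,C_0>0$ such that $c_0\Id\le H\le C_0\Id$ on $\T$ and on
every $d$-regular graph of girth at least five.
\end{lem}

\begin{proof}
Let $\dot m$ be finitely supported, and let $\phi_E:=\dot b_E/b_E$ be the
logarithmic derivative of $b_E$ at $m^*$ in direction $\dot m$. Under the law
$b_E$ we have $\E\phi_E=0$ and $\E[\phi_Ex^I]=\dot m_I$, and
$$
	\langle\dot m,H\dot m\rangle=\sum_v\E\phi_v^2-\sum_e\E\phi_e^2.
$$
Put $a_v:=\dot m_{\{v\}}$, $t_{uv}:=\dot m_{\{u,v\}}$ for edges $uv$, and
$s:=(A-d\mu)a$. For $e=uv$,
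$$
	\E\phi_e^2=\sigma^{-2}(a_u^2+a_v^2-2\mu a_ua_v+t_{uv}^2).
$$
On the star of $v$, the families $\{x_v\}$, $\{x_u-\mu x_v\}_{u\sim v}$ and
$\{x_ux_v-\mu\}_{u\sim v}$ are mutually orthogonal. The Gram matrix of each of
the last two has eigenvalue $\sigma^2\gamma$ on the constant vector, and
$\sigma^2(1-\beta)>\sigma^2\gamma$ on its complement. Bessel's inequality gives
$$
	\E\phi_v^2\ge a_v^2+
	\sum_{u\sim v}\frac{(a_u-\mu a_v)^2+t_{uv}^2}{\sigma^2(1-\beta)}
	+\frac{s_v^2}{d\sigma^2}\Big(\frac1\gamma-\frac1{1-\beta}\Big).
$$
Summing, and using $1-\beta=\frac{d-\gamma}{d-1}$, we obtain
\begin{multline}\label{eq:quad}
	(d-\gamma)\sigma^2\langle\dot m,H\dot m\rangle\ge
	(d-1)\gamma\sigma^2\|a\|_2^2-\mu(d-2+\gamma)\langle a,s\rangle\\
	+\frac{1-\gamma}{\gamma}\|s\|_2^2+(d-2+\gamma)\|t\|_2^2.
\end{multline}
The quadratic form in $(a,s)$ has discriminant
$\mu^2(d-\gamma)^2-4(d-1)(1-\gamma)<0$. Therefore
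$\langle\dot m,H\dot m\rangle\gtrsim\|a\|_2^2+\|t\|_2^2\gtrsim
\sum_e\E\phi_e^2$. It follows that
$\langle\dot m,H\dot m\rangle\gtrsim\sum_v\E\phi_v^2\gtrsim\|\dot m\|_2^2$.
\end{proof}

\begin{rmk}
The terms of \eqref{eq:quad} that involve $a$ and $s$ form a multiple of
$\|(A-z)a\|_2^2$ for a nonreal number $z$. The inverse of this form is a
multiple of $\mathrm{Im}\,(A-z)^{-1}$. This is the resolvent approximation of
spectral projections used in \cite{SvH}, and it explains why no assumption on
the spectrum of $G$ is required.
\end{rmk}

\begin{lem}[Exactness on the tree]\label{lem:exact}
On $\T$, the covariance matrix $\Sigma$ of $(x^I)_{I\in\mathcal I}$ equals
$H^{-1}$, and the joint cumulants of these variables are given by the
right-hand side of \eqref{eq:tree} at $m^*$.
\end{lem}

\begin{proof}
For a finite subtree $Q$, define $\Gamma_Q$ by restricting the sums in
\eqref{eq:bethe} to the vertices and edges of $Q$. The spins in the stars of
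$Q$ have law $\prod_vb_v/\prod_eb_e$. Tilting by $\exp\sum_Ih_Ix^I$, with $I$
contained in these stars, preserves the Markov property and hence this product
form. Thus $\Gamma_Q(m)$ is minus the entropy of the tilted law with moments
$m$. Up to an affine function, it is therefore the Legendre transform of the
cumulant generating function (cf.\ \cite{WJ}). In particular, \eqref{eq:tree}
for $\Gamma_Q$ gives the true cumulants, and the inverse Hessian of $\Gamma_Q$
is a principal submatrix of $\Sigma$. Letting $Q\uparrow\T$ shows that
$H\Sigma=\Id$ entrywise.

Along a path in $\T$, the consecutive pairs of spins $(x_{n-1},x_n)$ form a
Markov chain, and
\begin{align*}
	\E[x_{n+1}|x_{n-1},x_n]&=\mu(1-\beta)x_n+\beta x_{n-1},\\
	\E[x_nx_{n+1}-\mu|x_{n-1},x_n]&=\beta(x_{n-1}x_n-\mu).
\end{align*}
Its nontrivial eigenvalues are $\beta$ and the roots of
$z^2-\mu(1-\beta)z-\beta$. By \eqref{eq:cond}, these roots are nonreal and have
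modulus $|\beta|^{1/2}$. Covariances at distance $r$ are thus
$O(|\beta|^{r/2})$. As $(d-1)|\beta|<1$, the columns of $\Sigma$ lie in
$\ell^2$, and Lemma \ref{lem:hess} gives $\Sigma=H^{-1}$.

Now all flattenings of the factors in \eqref{eq:tree} for $\Gamma_Q$ are
uniformly bounded and converge strongly as $Q\uparrow\T$. By the proof of Lemma
\ref{lem:contract}, the same holds for their contractions.
\end{proof}

\subsection{Transfer to finite graphs}

Call a tensor on $\T$ \emph{local} if it is invariant under automorphisms and
vanishes unless all its indices lie in a ball of some fixed radius. A local
tensor defines a tensor on every $d$-regular graph $G$ of large girth, which we
denote by the same symbol. When the girth is large enough, this transfer
commutes with any given finite collection of contractions, and preserves the
$\ell^1$ and $\ell^2$ norms of the arrays obtained by fixing an index. It does
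not preserve operator norms.

For a polynomial $p$ that is positive on $[c_0,C_0]$, let
$\delta(p):=\max_{[c_0,C_0]}|p(t)-t^{-1}|$. We always assume $\delta(p)\le1$.
Define tensors $\kappa^p$ of orders $2,\ldots,2D$ by replacing $H^{-1}$ with
$p(H)$ in \eqref{eq:tree} at $m^*$, and restricting the free indices to single
vertices. These tensors are local. Let $\kappa$ be the true cumulants of the
spins on $\T$. Lemmas \ref{lem:contract}, \ref{lem:hess} and \ref{lem:exact}
give
\begin{equation}\label{eq:approx}
\begin{aligned}
	\|\kappa\|_\flat&=O(1),&
	\|\kappa^p-\kappa\|_\flat&=O(\delta(p))&&\text{on }\T,\\
	\|\kappa^p\|_\flat&=O(1),&
	\|\kappa^p-\kappa^q\|_\flat&=O(\delta(p)+\delta(q))&&\text{on }G.
\end{aligned}
\end{equation}

Our aim is to show that $L^p:=\Exp(\kappa^p)$ is nearly positive on $G$. We
begin with its restriction to the family $\mathcal S_r$ of nonempty sets of size
at most $D$ and diameter at most $r$.

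\begin{lem}[One cluster]\label{lem:one}
For every $r$ and $\delta>0$ there is a polynomial $q$ with
$\delta(q)\le\delta$ such that $L^q|_{\mathcal S_r}\ge-\delta\Id$ on every $G$
of sufficiently large girth.
\end{lem}

\begin{proof}
By \eqref{eq:Exp} and \eqref{eq:tree}, $L^q_{S,T}$ is a sum over forests with
leaves $S\sqcup T$, each of whose components has leaves in both $S$ and $T$.
Call a forest \emph{reducible} if removing one edge separates $S$ from $T$. It
is then a tree, and the edge is unique as there are no vertices of degree two.
Cutting this edge gives
$$
	L^q=V^qq(H)(V^q)^*+J^q.
$$
Here $J^q$ is the sum over irreducible forests. The entry $V^q_{S,I}$ is the
sum over trees with leaves $S$ and one further leaf with index
$I\in\mathcal I$, whose edge carries the identity instead of $q(H)$. The first
term is positive semidefinite on $G$, so it remains to bound $J^q$. Let $V,J$
be the corresponding sums on $\T$ with $\Sigma$ in place of $q(H)$.

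\smallskip
\emph{Step 1: $J|_{\mathcal S_r}$ is local, and is positive semidefinite on
$G$.} Let $\psi_S$ be the Appell polynomials of the random field on $\T$. By
Lemma \ref{lem:exact}, $(V\Sigma)_{S,I}$ is the joint cumulant of
$(x_i)_{i\in S}$ and $x^I$, which equals $\E[\psi_Sx^I]$. Hence $V\Sigma V^*$ is
the Gram matrix of the projections of the $\psi_S$ on the closed span
$\mathcal L$ of the centered variables $x^I-m_I^*$. By \eqref{eq:gram}, $J$ is
the Gram matrix of their projections on $\mathcal L^\perp$.

For a finite subtree $Q$, let $\mathcal F_Q$ be the space of functions of the
spins in the stars of $Q$. If $Q$ has at least two vertices, let $\mathcal N_Q$
be the subspace of $\mathcal F_Q$ orthogonal to $\mathcal F_{Q'}$ for all proper
subtrees $Q'$, and let $\Pi_Q$ be the projection on it. We claim that
$$
	\mathcal N_Q\perp\mathcal F_{Q'}\quad\text{whenever }Q\not\subseteq Q'.
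$$
Indeed, by the Markov property, conditional expectation given the stars of $Q$
maps $\mathcal F_{Q'}$ into $\mathcal F_{Q''}$. Here $Q''$ is $Q\cap Q'$ if this
is nonempty, and is otherwise the vertex of $Q$ nearest to $Q'$. In both cases
it is a proper subtree of $Q$.

Thus the spaces $\mathcal N_Q$ are orthogonal to each other and to $\mathcal L$.
By induction on $Q$, each centered element of $\mathcal F_Q$ lies in
$\mathcal L\oplus\bigoplus_{Q'\subseteq Q}\mathcal N_{Q'}$. Consequently
$$
	J_{S,T}=\sum_Q\E[(\Pi_Q\psi_S)(\Pi_Q\psi_T)],
$$
and $\Pi_Q\psi_S=0$ unless $Q$ is contained in the subtree spanned by $S$. On
$\mathcal S_r$, this is a sum over subtrees $Q$ of diameter at most $r$ of
positive semidefinite matrices supported within distance $r$ of $Q$. The
decomposition is equivariant, so it transfers to $G$.

\smallskip
\emph{Step 2: on $\T$ we have
$\sum_{T\in\mathcal S_r}|J^q_{S,T}-J_{S,T}|\le C_r\delta(q)$ for all $S$.}
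By multilinearity, it suffices to bound the sum over $T\in\mathcal S_r$ of the
absolute values of an irreducible forest by $C_r$, when its edges carry
arbitrary matrices of norm at most one.

By Menger's theorem, the forest contains two edge-disjoint paths from $S$ to
$T$. They share at most one vertex. If they do share one, we split it into two
adjacent vertices, one on each path, by writing its tensor as
$$
	F_{\alpha\alpha'}=\sum_{\alpha''}1_{\alpha=\alpha''}F_{\alpha''\alpha'}.
$$
The new index $\alpha''$ ranges over lists of sets contained in a common star,
so both factors have $\flat$-norm $O(1)$ by the Schur test. We may thus assume
that the paths are vertex-disjoint.

If the paths lie in the same component, cut an edge between them, and assign
its matrix to one side. Now divide the components into two groups that each
contain one of the paths. For fixed $S$, the value of the forest takes the form
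$\sum_cF'_{T'c}F''_{T''c}$, where $T'$ and $T''$ are nonempty and partition $T$.
(The index $c$ is absent if no edge was cut.) Every component contains a leaf
of $S$, whose index is fixed, so $\|F'\|_2,\|F''\|_2=O(1)$. As $T$ has diameter
at most $r$, each $T'$ occurs with at most $C_r$ sets $T''$, and vice versa. The
claim follows from Cauchy--Schwarz.

\smallskip
The matrix $(J^q-J)|_{\mathcal S_r}$ is symmetric and local, so the bound of
Step 2 also holds on $G$, where it controls the operator norm. It remains to
choose $q$ with $\delta(q)$ sufficiently small.
\end{proof}

\begin{lem}[Many clusters]\label{lem:many}
If $\delta(p)\le\delta\le1$, then $L^p\ge-O(\delta)\Id$ on every $G$ of
sufficiently large girth.
\end{lem}

\begin{proof}
Choose $R\ge1$ so that $\kappa^p$ vanishes unless its indices are within
distance $R$ of each other. If $L^p_{S,T}\ne0$, each point of $T$ is within
distance $R$ of $S$. The absolute row sums of $L^p$ are therefore at most a
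constant $C_R$. Choose an integer $n\ge C_RD^2/\delta$, and let $r_j:=10^jR$ for
$1\le j\le n$. Apply Lemma \ref{lem:one} with $r=r_n$. By \eqref{eq:approx} and
\eqref{eq:lip}, we have $\|L^p\|=O(1)$ and $\|L^p-L^q\|=O(\delta)$, so that
\begin{equation}\label{eq:cluster}
	-O(\delta)\Id\le L^p|_{\mathcal S_r}\le O(1)\Id.
\end{equation}
Crucially, these constants do not depend on $R$ or $r$.

Call $S$ \emph{$j$-separated} if no distance between its points lies in
$(r_j,10r_j]$, and let $P_j$ be the coordinate projection on such sets. Each $S$
is $j$-separated for all but at most $\binom D2$ values of $j$. The Schur test
gives
$$
	\bigg\|L^p-\frac1n\sum_{j=1}^nP_jL^pP_j\bigg\|
	\le\frac{C_RD^2}{n}\le\delta.
$$

A $j$-separated set splits into clusters of diameter at most $r_j$ at mutual
distance greater than $10r_j$. If $S,T$ are $j$-separated, each cluster of one
is within distance $R$ of at most one cluster of the other. Hence $L^p_{S,T}=0$
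unless they have the same number $k$ of clusters, and in that case
\eqref{eq:Exp} factorizes as
$$
	L^p_{S,T}=\sum_{\pi}\prod_{a=1}^kL^p_{S_a,T_{\pi(a)}}.
$$
Here $S_a,T_a$ are the clusters and $\pi$ ranges over permutations of $[k]$.
Thus $P_jL^pP_j$ is a direct sum over $k\le D$ of compressions of
$(L^p|_{\mathcal S_r})^{\otimes k}$, namely to the orthonormal vectors
$k!^{-1/2}\sum_\pi e_{S_{\pi(1)}}\otimes\cdots\otimes e_{S_{\pi(k)}}$. By
\eqref{eq:cluster}, it is bounded below by $-O(\delta)\Id$.
\end{proof}

\subsection{Completion of the proof}

Two errors remain: $\kappa^p$ satisfies \eqref{eq:bool} only approximately, and
$L^p$ is only approximately positive. A small amount of independent noise
absorbs both.

\begin{proof}[Proof of Proposition \ref{prop:tree}]
Let $\delta(p)\le\delta\le1$, and define $\pE$ on $G$ by \eqref{eq:def} with
$\kappa_S=\kappa^p_S$. By induction from \eqref{eq:bool}, its cumulants
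$\tilde\kappa$ up to order $2D$ are the transfer of local tensors on $\T$. The
true cumulants $\kappa$ satisfy \eqref{eq:bool} exactly. Thus Lemma
\ref{lem:stab} and \eqref{eq:approx} show that
$\Delta:=\tilde\kappa-\kappa^p$ has $\flat$-norm $O(\delta)$ on $\T$. In
particular, fixing an index of $\Delta$ leaves an array of Euclidean norm
$O(\delta)$, and this remains true on $G$.

As $\Delta_{S,T}=0$ for disjoint $S,T$, we can write the matrix $\Delta$ as
$\sum_i\Delta^{(i)}$, where $\Delta^{(i)}_{S,T}:=\Delta_{S,T}/|S\cap T|$ if
$i\in S\cap T$ and is zero otherwise. Each $\Delta^{(i)}$ has norm $O(\delta)$,
and each set belongs to the support of at most $D$ of them. Hence
$\|\Delta\|=O(\delta)$ on $G$. Combining \eqref{eq:gram}, \eqref{eq:lip} and
Lemma \ref{lem:many}, and noting that $\pE\psi_S=0$ for $S\ne\varnothing$, we
obtain
\begin{equation}\label{eq:almost}
	\pE\Big(\sum_{|S|\le D}g_S\psi_S\Big)^2\ge
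	g_\varnothing^2-C\delta\sum_{S\ne\varnothing}g_S^2.
\end{equation}

Fix $\rho\in[2^{-1/2},1)$ and put $w:=\rho^{-2}-1\in(0,1]$. Let $x'$ be obtained
from $x$ by flipping each spin independently with probability
$\frac{1-\rho}2$, and define $\pE'f:=\pE\,\E[f(x')|x]$. For multilinear $f$ of
degree at most $D$, write $g(x):=f(\rho x)=\sum_Sg_S\psi_S(x)$. Given $x$, the
variables $x_i'-\rho x_i$ are independent and centered with variance
$1-\rho^2$, so
$$
	\E[f(x')^2|x]=\sum_Tw^{|T|}(\partial^Tg)(x)^2.
$$
Moreover, $\partial^T\psi_S=1_{T\subseteq S}\,\psi_{S\setminus T}$. Applying
\eqref{eq:almost} to each $\partial^Tg$ gives
$$
	\pE'f^2\ge(w^D-2^DC\delta)\sum_Sg_S^2.
$$
Finally, $\pE'x_ux_v=\rho^2\kappa^p_{uv}=\rho^2(\mu+O(\delta))$ for every edge.
We conclude by choosing first $\rho$ close to one and then $\delta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cut}]
Proposition \ref{prop:tree} gives
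$\MC_{2D}(G)\ge\frac{1-\mu}{2}-\varepsilon$ for graphs of large girth. To
choose the law of $y$, we need only specify that of $\sum_jy_j$. Full support
can be arranged afterwards by mixing in a small amount of the i.i.d.\ law with
the same mean, as \eqref{eq:cond} is a strict inequality.

For general $d\ge4$, let $\sum_jy_j$ have mean $d\mu=-2\sqrt{d-3}$ and be
supported on two consecutive points of $\{-d,-d+2,\ldots,d\}$. Its variance is
at most one, so
$$
	\gamma\le\frac{d}{d^2-4d+12}<\frac{2}{d-1}.
$$
Thus $\mu^2(d-\gamma)^2\le4(d-3)<4(d-1)(1-\gamma)$.

If $d=k^2+1$ with $k\ge3$ odd, let $\sum_jy_j$ equal $-2k+2$ with probability
$t$, and $-2k$ otherwise. As $t\downarrow0$, we have $d\mu=-2k+2t$ and
$\gamma=\frac{4dt}{(d-2)^2}+O(t^2)$, whence
$$
	\frac{\mu^2(d-\gamma)^2}{4(d-1)(1-\gamma)}
	=1-\Big(\frac2k-\frac4{k^2-1}\Big)t+O(t^2).
$$
This is less than one for small $t>0$, since $k^2-1>2k$. Part (i) follows.

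For part (ii), we use the pairing model of random regular multigraphs. For
fixed $d$ and $g$, its probability of being simple with girth at least $g$ is
bounded away from zero \cite[\S2]{Wo}. Moreover, any function that changes by at
most a constant when two pairs are switched has subgaussian deviations from its
mean on the scale $\sqrt N$ \cite[Theorem 2.19]{Wo}. This applies to
$N\,\SOS_{2D}(-A)$, because $|\pE x_ux_v|\le1$ for every pseudoexpectation. Part
(i) therefore forces $\MC_{2D}\ge\frac12+\frac{\theta_d}{d}-2\varepsilon$ with
probability $1-o(1)$. Conditioning on simplicity yields the uniform
distribution, and $\varepsilon$ was arbitrary.
\end{proof}

\end{document}
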